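\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathcal M}
\newcommand{\UU}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}

\title{The size of the error term for integer points on Markoff--Hurwitz varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gamburd, Magee and Ronan showed that the number of unexceptional integer solutions of size at most $R$ to
\[
x_1^2+\dots+x_n^2=ax_1\cdots x_n+k
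\]
is asymptotic to $c(\log R)^\beta$. For $n\ge4$ we prove that the error is $O((\log R)^{\beta-c_1/n})$, with $c_1>0$ absolute. This saving is optimal up to a factor $\log n$: for large $n$ and $|k|\le n-3$ the error is $\Omega_\pm((\log R)^{\beta-c_2(\log n)/n})$. For $4\le n\le7$ we also obtain a finite expansion with an explicit error exponent, which is less than $2$ when $n=4$.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix integers $n\ge3$, $a\ge1$ and $k$, and let $V$ be the affine variety defined by the \emph{Markoff--Hurwitz equation}
\begin{equation}\label{eq:MH}
x_1^2+\dots+x_n^2=ax_1\cdots x_n+k.
\end{equation}
For certain $k\ge n-2$ it carries families of integer points of at least linear growth. These form the \emph{exceptional set} $\E$, the union of the $\mathrm{Aut}(V)$-orbits of the positive integer solutions $x_1\le\dots\le x_n$ with $ax_1\cdots x_{n-2}=2$. We study
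\[
\NN(R)=\#\{x\in V(\Z)-\E:\ \max|x_i|\le R\}.
\]

For Markoff's equation ($n=a=3$, $k=0$), Zagier \cite{Z} proved $\NN(R)=c(\log R)^2+O((\log R)^{1+\e})$. McShane and Rivin \cite{MR} reduced the error to $O(\log R\log\log R)$, and Risager \cite{Ri} recently gave a formula with error $o(\log R)$. For $n\ge4$ and $k=0$, Baragar \cite{B1,B2} found that the growth is $(\log R)^{\beta+o(1)}$, where $\beta=\beta(n)$ satisfies
\begin{equation}\label{eq:table}
2.430<\beta(4)<2.477,\qquad 2.730<\beta(5)<2.798,\qquad 2.963<\beta(6)<3.048.
\end{equation}
De Leo \cite{DL} has certified many more digits. The strongest published counting result we know of for $n\geq4$ is the following.

\begin{thm}[Gamburd--Magee--Ronan \cite{GMR}]\label{thm:GMR}
If $V(\Z)-\E$ is infinite, then $\NN(R)\sim c(\log R)^\beta$ for some $c=c(n,a,k)>0$.
\end{thm}

We ask how large a power of $\log R$ can be saved in this formula. The case $n=3$ suggests an error $O((\log R)^{\beta-1+\e})$. Our first two theorems show that this is false for large $n$, and that the best saving is $n^{-1+o(1)}$.

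\begin{thm}\label{thm:upper}
There is an absolute constant $c_1>0$ such that, if $n\ge4$ and $V(\Z)-\E$ is infinite,
\[
\NN(R)=c(\log R)^\beta+O_{n,a,k}\big((\log R)^{\beta-c_1/n}\big).
\]
\end{thm}

\begin{thm}\label{thm:omega}
There are absolute constants $n_0,c_2$ such that, if $n\ge n_0$, $|k|\le n-3$ and $V(\Z)$ is infinite, then
\[
\frac{\NN(R)-c(\log R)^\beta}{(\log R)^{\beta-c_2(\log n)/n}}
\]
is unbounded both above and below as $R\to\infty$.
\end{thm}

Theorem \ref{thm:omega} applies to Hurwitz's equation $a=n$, $k=0$ for every $n\ge n_0$. In few variables we obtain an explicit exponent, at the price of finitely many secondary terms, as in the hyperbolic lattice point theorem of Lax and Phillips \cite{LP}.

\begin{thm}\label{thm:small}
Let $4\le n\le7$, let $V(\Z)-\E$ be infinite, and put $\delta_n=(2\beta+1-n)/n$. There are finitely many $s_j\in\mathbf C$ with $\beta-\delta_n<\Re s_j<\beta$, and polynomials $P_j$, such that for every $\e>0$
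\[
\NN(R)=c(\log R)^\beta+\sum_j(\log R)^{s_j}P_j(\log\log R)+O_{a,k,\e}\big((\log R)^{\beta-\delta_n+\e}\big).
\]
\end{thm}

By \eqref{eq:table}, $\delta_4>0.46$, $\delta_5>0.29$ and $\delta_6>0.15$, and for $n=4$ the remainder is $O((\log R)^{1.99})$. Inequality \eqref{eq:beta} below gives $3<\beta(7)<5$, so $0<\delta_n<1$ in all four cases.

\begin{rem}
We have not removed the factor $\log n$ between Theorems \ref{thm:upper} and \ref{thm:omega}, and we have not computed $c_1$, $c_2$ or $n_0$. We do not know whether any $s_j$ actually occurs in Theorem \ref{thm:small}.
\end{rem}

As in \cite{Z,B1,GMR}, taking logarithms leads to a linear semigroup. From now on $d=n-1\ge3$. For $y\in\R^d$ put
\[
S(y)=y_1+\dots+y_d,\qquad \ell_j(y)=S(y)-y_j,\qquad A_jy=y+\ell_j(y)e_j .
\]
Let $T=\{(j,m):2\le j\le d,\ m\ge1\}$. The letter $\g=(j,m)$ acts on $\R^d$ by $A_j^m$ followed by the exchange of coordinates $1$ and $j$. These are the accelerated generators of \cite{GMR}, except that we do not sort the coordinates. Words in $T$ act by composition. Set
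\[
\Delta=\{w\in\R_{\ge0}^d:S(w)=1,\ w_1=\max_j w_j\},\qquad r_\g(y)=S(\g y),\qquad \g.w=\g w/r_\g(w).
\]
Each letter maps $\Delta$ into $\Delta_0=\{w\in\Delta:w_1\ge1/2\}$. For $s=\sigma+it$ define
\[
\LL_sf(w)=\sum_{\g\in T}r_\g(w)^{-s}f(\g.w)\quad(\sigma>1),\qquad \psi_s=\sum_{N\ge0}\LL_s^N1\quad(\sigma>\beta).
\]
We regard $\psi_s$ as a Lipschitz function on $\Delta$, and write $\|f\|_{(s)}=\|f\|_\infty+\Lip(f)/|s|$. Our three theorems come from the following three statements.

\begin{thm}\label{thm:gap}
For an absolute $c_3\in(0,1)$, $\psi_s$ continues meromorphically to $\sigma>\beta-c_3/d$. Its only pole there is a simple pole at $\beta$, and $\|\psi_s\|_{(s)}\ll_n|t|$ there when $|t|$ is large.
\end{thm}

\begin{thm}\label{thm:poles}
Let $d$ be large. Then $\psi_s$ continues meromorphically to the rectangle $|\sigma-\beta|<(\log d)^{-3}$, $|t|<d^6$, where its only real pole is $\beta$. There is a set $I$ of $d^2$ integers in $[0,d^5]$ such that, for each nonzero $t\in I-I$, $\psi_s$ has a simple pole at a point $s_0=\beta+it+O((\log d)/d)$. The residue is a nonzero multiple of a function $h_0$ with $\|h_0\|_\infty\ll1$ and $\Lip h_0\ll d^8$, and
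\[
h_0(w)=(1-\min_jw_j)^{-s_0}+O(d^{-0.58})
\]
whenever all but at most $(\log d)^2$ coordinates of $w$ equal $\min_jw_j$.
\end{thm}

\begin{thm}\label{thm:axis}
Let $\sigma_0>d/2$. Then $\psi_s$ continues meromorphically to $\sigma\ge\sigma_0$ with finitely many poles, and $\|\psi_s\|_{(s)}\ll_{n,\sigma_0}|t|^{(d-1)/2}$ there when $|t|$ is large.
\end{thm}

\subsection{Connection to earlier work on transfer operators}

The standard route to a pole-free strip is Dolgopyat's method of majorants \cite{D}, which Baladi and Vall\'ee \cite{BV} adapted to continued fractions. Li \cite{Li} obtained such strips for random matrix products from sum-product estimates. These works do not specify the width. Quantitative forms of Dolgopyat's method \cite{DJ,BLT} express it through regularity constants of a measure, which we do not control uniformly in $d$. We keep the majorants, and follow their losses along a random orbit, much as in \cite{TZ}. In place of regularity we use a covering argument: two nearby points at which little cancellation occurs can differ appreciably in only a few coordinates.

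Producing poles by simultaneous approximation is familiar from self-similar strings \cite{LvF}. It works here because, when $n$ is large, most moves nearly double the logarithm of the largest coordinate. The almost orthogonality behind Theorem \ref{thm:axis} is the mechanism used by Tsujii \cite{T}, Faure \cite{F}, and Arnoldi, Faure and Weich \cite{AFW} for one-dimensional maps. Our maps are not conformal and have infinitely many branches.

\subsection{Paper organization}

Section \ref{sec:trees} arranges the solutions in trees and linearizes them. Section \ref{sec:convert} deduces Theorems \ref{thm:upper}--\ref{thm:small} from Theorems \ref{thm:gap}--\ref{thm:axis}. Section \ref{sec:linear} proves Theorems \ref{thm:gap} and \ref{thm:poles}, given a high frequency bound that is established in Section \ref{sec:high}. Section \ref{sec:axis} proves Theorem \ref{thm:axis}. What we need from \cite{GMR} is stated in Theorem \ref{thm:GMR} and Propositions \ref{prop:forest} and \ref{prop:GMR}.

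\subsection{Notation}

Implied constants, and constants called $C$, are absolute unless we indicate otherwise. On $\R^d$ the norm $\|\cdot\|$, diameters and $\Lip$ refer to $\ell^\infty$, while $\Lip_1$ refers to $\ell^1$. We put $\mathbf 1=(1,\dots,1)$ and $\kappa=\log_2(3/2)=0.5849\ldots$.

\section{Trees of Markoff--Hurwitz tuples}\label{sec:trees}

\subsection{Base points}

In the variables $z=a^{1/(n-2)}x$, passing to the other root of \eqref{eq:MH} in one coordinate is the \emph{move} $z_j\mapsto\prod_{i\ne j}z_i-z_j$. We now number the entries from $0$ to $d$, with the two largest first. A \emph{node} is a real tuple $z=(z_0,\dots,z_d)$ with
\[
z_1\ge z_j\ge1\ \ (j\ge2),\qquad \alpha(z):=z_2\cdots z_d\ge3,\qquad(\alpha(z)-1)z_1\le z_0\le\alpha(z)z_1 .
\]
For $1\le j\le d$ define $z'=\lambda_jz$ by $z_0'=\prod_{i\ne j}z_i-z_j$, $z'_1=z_0$, and $z_j'=z_1$ if $j\ge2$, leaving the other entries alone. Then $\alpha(z')\ge\alpha(z)$ and $z_0'=\alpha(z')z_1'-z_j$. So $z'$ is a node, and $z_1'\ge2z_1$.

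\begin{prop}[{\cite[Sections 2 and 3.1]{GMR}}]\label{prop:forest}
Suppose $V(\Z)-\E$ is infinite. Up to $O_{n,a,k}(1)$, $\NN(R)$ is $2^{n-1}$ times the corresponding count of positive solutions. There is a finite nonempty list $\UU$ of nodes, with repetitions allowed, such that
\begin{equation}\label{eq:forest}
\NN(R)=2^{n-1}\MM(\log R+b)+O_{n,a,k}(1),\qquad b=\frac{\log a}{n-2}.
\end{equation}
Here $\MM(L)$ counts the pairs of a $z\in\UU$ and a word $\lambda$ in $\lambda_1,\dots,\lambda_d$ with $\log(\lambda z)_0\le L$.
\end{prop}

The base points in \cite{GMR} satisfy $\alpha\ge3$, and become nodes after one move. For Theorem \ref{thm:omega} we need to know that there are few of them. This follows from Hurwitz's descent \cite{H}.

\begin{lem}\label{lem:few}
If $|k|\le n-3$, then $\UU$ can be chosen to have $O(n^{1.05})$ distinct members up to permutation of entries. Each member has only $O(\log n)$ entries different from $e^b$, and the product of its entries is $n^{O(1)}$.
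\end{lem}

\begin{proof}
Let $x_1\le\dots\le x_n$ be a positive solution and $\alpha=ax_1\cdots x_{n-2}$. Then
\begin{equation}\label{eq:hurwitz}
\alpha x_{n-1}x_n-x_{n-1}^2-x_n^2=x_1^2+\dots+x_{n-2}^2-k>0,
\end{equation}
so $\alpha\ge3$ and $\E$ is empty. Moves preserve positivity, since the two roots in coordinate $j$ have product $\sum_{i\ne j}x_i^2-k>0$. A move at $j<n$ creates an entry of size at least $2x_n$. Call $x$ \emph{fundamental} if $2x_n\le\alpha x_{n-1}$. Otherwise $x_n>x_{n-1}$, and the move at $n$ lowers the maximum. Hence the positive solutions form a forest rooted at the fundamental ones, in which the children of any other vertex are given by the $d$ moves at its non-maximal entries. We take for $\UU$ the grandchildren of the roots.

For fundamental $x$ put $P=\alpha x_{n-1}x_n$. The left side of \eqref{eq:hurwitz} is at least $P-P/3-P/2=P/6$. If $q$ of $x_1,\dots,x_{n-2}$ exceed $12$, their squares sum to at most $qP/\alpha\le qP/12^q\le P/12$. Thus $P/12\le145n$. The number of multisets of integers $\ge2$ with product at most $X$ is at most $X^{1.01}\prod_{m\ge2}(1-m^{-1.01})^{-1}$. So there are $O(n^{1.01})$ roots up to order. Each has $O(\log n)$ entries other than $1$, and hence $O(\log^2n)$ grandchildren up to order. Finally, $\prod z_i\le aP\ll n^2$ at a root, and a move at most squares this product.
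\end{proof}

\subsection{Linearization}

The letter $\g=(j,m)\in T$ acts on nodes by $\g z=\lambda_1^{m-1}\lambda_jz$. Every word in the $\lambda_j$ consists, in a unique way, of a power $\lambda_1^{m_0}$ followed by a word in $T$. Put $y(z)=(\log z_1,\dots,\log z_d)$ and $S(z)=S(y(z))$.

\begin{lem}\label{lem:lin}
Let $z$ be a node and $\g=(j,m)\in T$. Then
\begin{enumerate}
\item[(a)] $0\le S(z)-\log z_0\le\min(2/\alpha(z),\,0.4\,S(z))$;
\item[(b)] $y(\g z)=\g y(z)-\eta e_1$ with $0\le\eta\le2m/\alpha(z)$;
\item[(c)] $\log\alpha(\g z)\ge S(z)/2$, and $\max(1.1,m/4)\,S(z)\le S(\g z)\le(m+1)S(z)$.
\end{enumerate}
\end{lem}

\begin{proof}
The difference in (a) lies in $[0,-\log(1-1/\alpha)]$, and $S(z)\ge\log\alpha\ge\log3$. After the move $\lambda_j$ the entries $z_2,\dots,z_d$ stay fixed, and their product $\alpha'$ satisfies $\log\alpha'=\ell_j(y(z))\ge S(z)/2$. By (a), each of the $m$ moves adds $\log\alpha'$ to the varying coordinate of $y$, up to a loss of at most $2/\alpha(z)$. This gives (b) and the upper bound in (c). The lower bounds follow from $S(\g z)\ge\log\alpha'+\log z_0$ and $S(\g z)\ge m\log(\alpha'-1)\ge\frac m2\log\alpha'$.
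\end{proof}

\section{From the linear series to the nonlinear count}\label{sec:convert}

\subsection{The Dirichlet series}

Let $\UU_N$ be the list of the nodes $\omega\lambda_1^{m_0}z$ with $z\in\UU$, $m_0\ge0$ and $\omega\in T^N$. By Lemma \ref{lem:lin}(c) and the bound $S(\lambda_1^{m_0}z)\ge(m_0+1)\log2$, each sum $\sum_{z\in\UU_N}S(z)^{-\sigma}$ converges for $\sigma>1$. A sum over $z'\succeq z$ will mean a sum over $z'=\omega z$, where $\omega$ runs through all words in $T$, including the empty one. The Dirichlet series of $\MM$ is
\[
Z(s)=\sum_{z\in\UU_0}\sum_{z'\succeq z}(\log z'_0)^{-s}.
\]
It converges for $\sigma>\beta$ by Theorem \ref{thm:GMR}. For $f$ on $\Delta$ put $f^{[s]}(y)=S(y)^{-s}f(y/S(y))$, and define
\begin{align*}
E_s[f](z)&=\sum_{z'\succeq z}\sum_{\g\in T}\big(f^{[s]}(y(\g z'))-f^{[s]}(\g y(z'))\big),\\
E^0_s(z)&=\sum_{z'\succeq z}\big((\log z_0')^{-s}-S(z')^{-s}\big).
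\end{align*}

\begin{lem}\label{lem:defect}
Both series converge locally uniformly in $\sigma>1$. For $3/2\le\sigma\le\beta+1$ and $0<\e\le1$,
\[
|E_s[f](z)|\ll_{n,\e}|s|^\e\|f\|_{(s)}S(z)^{-\sigma},\qquad|E_s^0(z)|\ll_{n,\e}|s|^\e S(z)^{-\sigma}.
\]
If also $d$ is large and $\log\alpha(z)\ge(\log d)^2$, then $|E_s[f](z)|\le d^Ce^{-(\log d)^2/3}|s|\,\|f\|_{(s)}S(z)^{-\sigma}$.
\end{lem}

\begin{proof}
The segment from $y(\g z')$ to $\g y(z')$ has direction $e_1$ and length at most $2m/\alpha(z')$. On it $S\ge S(\g z')\ge m/4$ and $|\partial_1f^{[s]}|\le|s|\,\|f\|_{(s)}S^{-\sigma-1}$. The corresponding term of $E_s[f]$ is therefore at most
\[
\min\big(2,\,8|s|/\alpha(z')\big)\|f\|_{(s)}S(\g z')^{-\sigma}\le8\big(|s|/\alpha(z')\big)^\e\|f\|_{(s)}S(\g z')^{-\sigma}.
\]
By Lemma \ref{lem:lin}(c), $\sum_\g S(\g z')^{-\sigma}\le d4^\sigma\zeta(\sigma)S(z')^{-\sigma}$, and $\log\alpha(\omega z)\ge\frac13(1.1)^N\log\alpha(z)$ for $\omega\in T^N$. Hence
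\[
|E_s[f](z)|\le8|s|^\e\|f\|_{(s)}S(z)^{-\sigma}\sum_{N\ge0}\big(d4^\sigma\zeta(\sigma)\big)^{N+1}\alpha(z)^{-\e(1.1)^N/3}.
\]
This gives the claims about $E_s[f]$, since $2^\beta\asymp d$ by \eqref{eq:betasize}. The series $E^0_s$ is treated in the same way, using Lemma \ref{lem:lin}(a).
\end{proof}

We have $\psi_s^{[s]}(y)=S(y)^{-s}+\sum_{\g\in T}\psi_s^{[s]}(\g y)$. Summing this over $y=y(z')$, $z'\succeq z$, gives
\[
\sum_{z'\succeq z}(\log z_0')^{-s}=\psi_s^{[s]}(y(z))+E_s[\psi_s](z)+E_s^0(z)
\]
for large $\sigma$, where all sums converge absolutely. Consequently, for any $N\ge0$,
\begin{equation}\label{eq:Z}
Z(s)=\sum_{i<N}\sum_{z\in\UU_i}(\log z_0)^{-s}+\sum_{z\in\UU_N}\Big(\psi_s^{[s]}(y(z))+E_s[\psi_s](z)+E_s^0(z)\Big).
\end{equation}
So in $\sigma>3/2$ the function $Z$ continues wherever $\psi_s$ does, with poles of no higher order. For $\sigma\le\beta+1$ it satisfies $Z(s)\ll_{n,a,k,\e}|s|^\e(1+\|\psi_s\|_{(s)})$.

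\subsection{Proofs of Theorems \ref{thm:upper} and \ref{thm:small} given the linear theorems}

In this subsection constants may depend on the equation. Suppose that $Z$ is meromorphic on $\sigma\ge\sigma_0$ with finitely many poles, none on the boundary, and that $Z(s)\ll|t|^A$ there for large $|t|$, with $A>0$. By Theorem \ref{thm:gap}, the only pole with $\sigma\ge\beta$ is the simple one at $\beta$.

Choose smooth functions $\phi_-\le1_{[0,1]}\le\phi_+$ on $[0,\infty)$ that agree with $1_{[0,1]}$ off $[1-\eta,1+\eta]$ and have $j$th derivatives $O_j(\eta^{-j})$. Their Mellin transforms are $1/s+O(\eta)$, and are also $O_B(|s|^{-1}(1+\eta|s|)^{-B})$ for every $B$. Mellin inversion and a shift of the contour to $\sigma=\sigma_0$ give
\[
\MM(L)=\sum\operatorname{Res}\frac{Z(s)L^s}{s}+O\big(\eta L^\beta+\eta^{-A}L^{\sigma_0}\big).
\]
With the best $\eta$ the error is $O(L^{\beta-(\beta-\sigma_0)/(A+1)})$. For Theorem \ref{thm:upper} take $\sigma_0=\beta-c_3/(2d)$ and $A=2$, using Theorem \ref{thm:gap}. For Theorem \ref{thm:small} take $\sigma_0$ slightly above $d/2$ and $A$ slightly above $(d-1)/2$, using Theorem \ref{thm:axis}. The saving is then arbitrarily close to $(2\beta-d)/(d+1)=\delta_n$. In both cases the shift by $b$ in \eqref{eq:forest} costs $O((\log R)^{\beta-1})$. \qed

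\subsection{Proof of Theorem \ref{thm:omega} given Theorem \ref{thm:poles}}

We must show that one of the poles $s_0$ of Theorem \ref{thm:poles} is not cancelled in \eqref{eq:Z}. Take $\UU$ from Lemma \ref{lem:few}, and put $N=\lceil(\log d)^{1/4}\rceil$ and $Y=\exp\sqrt{\log d}$. For large $d$, every $z\in\UU_N$ has $\log\alpha(z)\ge(\log d)^2$. All but $O(\log d)$ coordinates of $y(z)$ take the least possible value $b$, and $b\le S(z)/d$. By \eqref{eq:Z} and Lemma \ref{lem:defect}, the residue of $Z$ at $s_0$ is a nonzero multiple of
\begin{equation}\label{eq:res}
\sum_{z\in\UU_N}(S(z)-b)^{-s_0}\big(1+O(d^{-0.58})\big).
\end{equation}

A node of $\UU_N$ comes with exponents $m_0,\dots,m_N$. Call it \emph{short} if none exceeds $Y$, and put
\[
D(t)=\sum_{z\text{ short}}(S(z)-b)^{-\beta-it}.
\]
Fix a member of $\UU$. At most $(N+1)(d(m+1))^N$ of its descendants in $\UU_N$ have largest exponent $m$, and these have $S\ge m\log2$. Since $\beta\asymp\log d$, the descendants that are not short contribute $O(Y^{-\beta/2})$ to \eqref{eq:res}. A single descendant with $m_0=0$ and $m_1=\dots=m_N=1$ has $S\ll2^N\log d$, so it contributes at least $\exp(-C(\log d)^{5/4})\ge dY^{-\beta/2}$ to $D(0)$. For short nodes $1\le S(z)-b\le d$, so replacing $s_0$ by $\beta+it$ changes each term by a factor $1+O((\log d)^2/d)$. Thus \eqref{eq:res} equals $D(t)+O(d^{-0.58}D(0))$.

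Collect equal terms to write $D(t)=\sum_q\rho_qq^{-it}$ with $\rho_q>0$. Up to order, a child $\g z$ is determined by $m$ and the value of $z_j$. Hence the number of distinct $q$ is $O(n^{1.05}(CY\log d)^{N+1})$, which is at most $d^{1.1}$. It follows that
\[
\sum_{t,t'\in I}|D(t-t')|^2=\sum_{q,q'}\rho_q\rho_{q'}\Big|\sum_{t\in I}(q/q')^{it}\Big|^2\ge d^4\sum_q\rho_q^2\ge d^{2.9}D(0)^2 .
\]
The terms $t=t'$ contribute only $d^2D(0)^2$. So some nonzero $t\in I-I$ has $|D(t)|\ge\frac12d^{-0.55}D(0)$, and $Z$ has a pole at the corresponding $s_0$.

Choose $c_2$ so that $\vartheta=\beta-c_2(\log n)/n<\Re s_0$, and let $c'=2^{1-n}c$. Suppose that for one choice of sign and some $B$, the function $BL^\vartheta\pm(\MM(L)-c'L^\beta)$ is nonnegative for $L\ge1$. Its integral against $L^{-s-1}dL$ continues holomorphically along the real ray $s>\vartheta$, by Theorem \ref{thm:poles}. By Landau's theorem the integral converges for $\sigma>\vartheta$. This contradicts the pole at $s_0$, and \eqref{eq:forest} finishes the proof. \qed

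\section{The series of the linear semigroup}\label{sec:linear}

\subsection{Estimates uniform in the dimension}

The $\ell^1$ bound below is close to the contraction property used by Avila and Delecroix \cite{AD}.

\begin{lem}\label{lem:contract}
Let $\g=(j,m)$, $w\in\Delta$, $r=r_\g(w)$ and $S(v)=0$. Then $1+m/2\le r\le1+m$ and
\[
|d_w\log r_\g(v)|\le2|v_j|,\qquad\|d_w\g(v)\|_1\le\|v\|_1/r,\qquad r^{-2}\|v\|\le\|d_w\g(v)\|\le\tfrac89\|v\|.
\]
The $\ell^1$ bound holds for the projective action of $A_j^m$ on the whole standard simplex.
\end{lem}

\begin{proof}
We have $r=1+m(1-w_j)$, and $w_j\le1/2$ on $\Delta$. Before the exchange of coordinates, the image $v'$ of $v$ is given by $v_j'=v_j/r^2$ and $v_i'=v_i/r+mw_iv_j/r^2$ for $i\ne j$. Since $m\sum_{i\ne j}w_i=r-1$, we get $\|v'\|_1\le\|v\|_1/r$ and $\|v'\|\le(2r-1)r^{-2}\|v\|$. Conversely, $v_j=r^2v_j'$ and $v_i=rv'_i-mrw_iv'_j$, so $\|v\|\le r^2\|v'\|$.
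\end{proof}

It follows that $\log r_\g$ is $18$-Lipschitz for every word $\g$, and that
\begin{equation}\label{eq:trivial}
\|\LL_s^Nf\|_{(s)}\le19\,\|\LL_\sigma^N1\|_\infty\|f\|_{(s)} .
\end{equation}

If we postpone all exchanges of coordinates to the end, a word $\g$ becomes $A_{j_q}\cdots A_{j_1}$ followed by a permutation. This identifies $T^N$ with the sequences $(j_1,\dots,j_q)$ that have $j_1\ne1$ and consist of $N$ maximal runs of equal terms. Since $\ell_j\circ A_j=\ell_j$ and $\ell_i\circ A_j=\ell_i+\ell_j$ for $i\ne j$,
\begin{equation}\label{eq:dual}
\Big(\sum_i x_i\ell_i\Big)\circ A_j=\sum_i(A_jx)_i\,\ell_i,\qquad S=\frac1{d-1}\sum_i\ell_i .
\end{equation}

On functions symmetric in $w_2,\dots,w_d$, $\LL_s$ is the transfer operator of \cite{GMR}.

\begin{prop}[{\cite[Section 4]{GMR}}]\label{prop:GMR}
There is a positive symmetric Lipschitz function $h$ with $\LL_\beta h=h$. The function $\psi_s$ continues meromorphically to a neighborhood of $\sigma\ge\beta$, where its only pole is a simple pole at $\beta$.
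\end{prop}

We have $\LL_\sigma1(w)=\sum_{j\ge2}g_\sigma(w_j)$, where $g_\sigma(x)=\sum_{m\ge1}(1+m(1-x))^{-\sigma}$ is convex and increasing on $[0,1/2]$. So $\LL_\sigma1$ lies between $(d-1)g_\sigma(0)$ and $(d-1)g_\sigma(0)+2g_\sigma(1/2)$. Evaluating $\LL_\beta h=h$ at the extrema of $h$ gives
\begin{equation}\label{eq:beta}
(d-1)(\zeta(\beta)-1)\le1\le(d-1)(\zeta(\beta)-1)+2g_\beta(1/2).
\end{equation}
Hence $\beta>2$ and $2^\beta\ge d-1$. For $\sigma\ge3/2$ we have $g_\sigma(0)=2^{-\sigma}+O(3^{-\sigma})$ and $g_\sigma(1/2)\ll(2/3)^\sigma$. Therefore
\begin{equation}\label{eq:betasize}
d2^{-\beta}=1+O(d^{-\kappa}),\qquad2^\beta\asymp d,\qquad\|\LL_{\beta-1/2}1\|_\infty\ll1 .
\end{equation}
The same convexity argument gives, for $m'\in\{2,3\}$ and $\sigma\ge3/2$,
\begin{equation}\label{eq:long}
\sum_{j}\sum_{m\ge m'}r_{(j,m)}(w)^{-\sigma}\ll d(1+m')^{-\sigma}+(1+m'/2)^{-\sigma}.
\end{equation}

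Normalize $\max h=1$. Lemma \ref{lem:contract} gives $\Lip\log h\le2\beta+\frac89\Lip\log h$, and
\[
\Lip_1h\le2\beta g_\beta(1/2)+\tfrac23\|\LL_\beta1\|_\infty\Lip_1h .
\]
The second inequality shows that $\Lip_1h\to0$ as $d\to\infty$. So, uniformly in $d$,
\begin{equation}\label{eq:h}
h\asymp1,\qquad\Lip\log h\le18\beta .
\end{equation}

\subsection{The leading eigenvalue in high dimension}

Let $d$ be large. Put $N=\lceil(\log d)^2\rceil$ and $\eta=N^2d^{-\kappa}$, and note that $\eta^2=o(1/d)$. Let $\Omega$ be the rectangle $|\sigma-\beta|<1/N$, $|t|<d^6$. Define
\[
w^*=(2^{-1},2^{-2},\dots,2^{1-d},2^{1-d}),\qquad\Phi(s)=\LL_s1(w^*).
\]
We work in the space $\mathcal B$ of symmetric Lipschitz functions with the norm $\max(\|f\|_\infty,d^{-7}\Lip_1f)$.

\begin{prop}\label{prop:eigen}
There are holomorphic functions $\Lambda(s)\in\mathbf C$ and $h_s\in\mathcal B$ on $\Omega$ such that $\psi_s-h_s/(1-\Lambda(s))$ continues holomorphically to $\Omega$. Moreover $\Lambda(\beta)=1$, $\|h_s\|_{\mathcal B}\ll1$, and
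\begin{equation}\label{eq:eigen}
\Lambda(s)=\Phi(s)+O(\eta^2)=2^{\beta-s}+O(\eta).
\end{equation}
If $0\le x\le1/d$ and all coordinates of $w$ except the $N$ largest are $x+O(2^{-N})$, then
\begin{equation}\label{eq:hs}
h_s(w)=(1-x)^{-s}+O(\eta).
\end{equation}
\end{prop}

\begin{proof}
By symmetry we may keep the coordinates in decreasing order. The letter $(j,m)$ then deletes the $j$th entry and puts a new one in front. Call it \emph{plain} if $m=1$ and $j>2N$. By \eqref{eq:long}, the weights $r_\g^{-\sigma}$ of the other letters sum to $O(Nd^{-\kappa})$. Also $\LL_\sigma1\le1+O(1/N)$. So the words of length $N$ have total weight $O(1)$, and those that are not entirely plain have total weight $O(\eta)$.

Each of the $(d-2N)^N$ plain words deletes entries $x_1,\dots,x_N$ of the original $w$, none of them among its first $N$. Without normalization, the coordinate sum after $i$ steps is
\[
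S_i=2S_{i-1}-x_i=2^i\Big(1-\sum_{p\le i}2^{-p}x_p\Big),
\]
and the final vector is $(S_{N-1},\dots,S_0)$ followed by entries of $w$. As $|S_i-2^{i-N}S_N|\le1$, the final point is within $O(N2^{-N})$ of $w^*$ in $\ell^1$. Lemma \ref{lem:contract} also gives $\Lip_1\LL_s^Nf\ll(|s|+(2/3)^Nd^7)\|f\|_{\mathcal B}\ll d^6\|f\|_{\mathcal B}$. Therefore, in operator norm,
\[
\LL_s^N=P+O(\eta),\qquad\text{where }Pf=f(w^*)\,\LL_s^N1 .
\]
For $w$ as in \eqref{eq:hs}, the formula for $S_N$ gives $\LL_s^N1(w)=(d2^{-s})^N(1-x)^{-s}+O(\eta)$. In particular the rank one operator $P$, whose norm is $O(1)$, has the eigenvalue $\mu=\LL_s^N1(w^*)=(d2^{-s})^N+O(\eta)$, and $|\mu|\asymp1$.

The resolvent of $P$ is $z^{-1}+P/(z(z-\mu))$. By a Neumann series, the spectrum of $\LL_s^N$ lies within $O(\eta)$ of $\{0,\mu\}$, and the spectral projection $\Pi_s$ for the part near $\mu$ is $P/\mu+O(\eta)$. Thus $\Pi_s$ has rank one. It is holomorphic in $s$ and commutes with $\LL_s$. Put $h_s=\Pi_s1$ and define $\Lambda(s)$ by $\LL_sh_s=\Lambda(s)h_s$. This gives \eqref{eq:hs} and the statement about $\psi_s$, and $\Lambda(\beta)=1$ follows from Proposition \ref{prop:GMR}.

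Finally, $\Lambda(s)=\sum_{\g\in T} r_\g(w^*)^{-s}h_s(\g.w^*)/h_s(w^*)$. By \eqref{eq:hs} with $x=0$, the quotient is always $1+O(\eta)$. For plain $\g$ it is $1+O(d^72^{-N})$, because $\|\g.w^*-w^*\|_1\ll2^{-N}$. This proves the first equality in \eqref{eq:eigen}. The second follows from \eqref{eq:betasize}, since $r_\g(w^*)=2+O(2^{-N})$ for plain $\g$.
\end{proof}

By Cauchy's estimate,
\begin{equation}\label{eq:deriv}
\Lambda'(s)=-2^{\beta-s}\log2+O(N\eta)\qquad\big(|\sigma-\beta|\le1/(2N),\ |t|\le2d^5\big).
\end{equation}
If $s\in\Omega$, $|t|\le1$ and $\Lambda(s)=1$, then $|s-\beta|\ll\eta$ by \eqref{eq:eigen}, and so $s=\beta$ by \eqref{eq:deriv}. Thus $\beta$ is the only pole in $\Omega$ with $|t|\le1$.

\subsection{Proof of Theorem \ref{thm:poles}}

We look for integers $t$ with
\begin{equation}\label{eq:box}
|2^{it}-1|,\ |3^{it}-1|\le1/d,\qquad|(2-2^{-j})^{it}-1|\le e^{-\beta2^{-j}}\quad(2\le j\le\log_2\beta).
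\end{equation}
Cutting each circle into arcs of the corresponding length produces at most $49d^27^{\log_2\beta}e^{\beta/2}\le d^3$ boxes. So there is a set $I$ of $d^2$ integers in $[0,d^5]$ such that every $t\in I-I$ satisfies \eqref{eq:box}.

For such $t$ consider $\Phi(\beta+it)-\Phi(\beta)=\sum_{j,m} r^{-\beta}(r^{-it}-1)$, where $r=1+m(1-w_j^*)$. The terms with $m\ge3$ total $O(1/d)$, by \eqref{eq:long}. So do the terms with $m\le2$ and $j>7\log_2d$, because for them $r=m+1+O(d^{-7})$ and $r^{-it}=1+O(1/d)$. There remain $O(\log d)$ terms, and each is $O(1/d)$. Indeed, $r\ge2$ if $m=2$. If $m=1$, then $r^{-\beta}\le2^{-\beta}e^{\beta2^{-j}}$, and either $\beta2^{-j}\le1$ or \eqref{eq:box} applies.

Hence $\Lambda(\beta+it)=1+O((\log d)/d)$. By \eqref{eq:deriv}, $\Lambda'=-\log2+o(1)$ on the disc of radius $1/(2N)$ about $\beta+it$. Rouch\'e's theorem gives a simple zero $s_0=\beta+it+O((\log d)/d)$ of $1-\Lambda$. By Proposition \ref{prop:eigen}, $h_0=h_{s_0}$ has the required properties. \qed

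\subsection{Proof of Theorem \ref{thm:gap} given the high frequency bound}

\begin{prop}\label{prop:high}
There are absolute constants $C_0,c_0>0$ such that, for all $d\ge3$, $N\ge0$ and $s=\beta+it$ with $|t|\ge C_0\beta$,
\[
\|\LL_s^N1\|_{(s)}\ll|t|\,e^{-c_0N/d}.
\]
\end{prop}

Let $|t|\ge C_0\beta+1$. On the disc of radius $1/2$ about $\beta+it$, \eqref{eq:trivial} and \eqref{eq:betasize} bound $\LL_s^N1$ by $O(C^N)$. Proposition \ref{prop:high} applies on the vertical diameter. In either half disc, the harmonic measure of the semicircle seen from $\sigma+it$ is $O(|\sigma-\beta|)$. The two constants theorem gives
\[
\|\LL_s^N1\|_{(s)}\ll|t|\exp\big(-c_0N/d+C|\sigma-\beta|N\big).
\]
This is summable in $N$ for $|\sigma-\beta|\le c_3/d$, if $c_3$ is small. To the right of this strip use \eqref{eq:trivial} and $\LL_\sigma^N1\ll(2/3)^{N(\sigma-\beta)}$.

It remains to treat $|t|\le C_0\beta+1$. For bounded $d$ we use Proposition \ref{prop:GMR} and compactness, decreasing $c_3$ if necessary. For large $d$ we must show that $\Lambda(s)\ne1$ when $1\le|t|\le C_0\beta+1$ and $\beta-c_3/d\le\sigma\le\beta$. Choose $j$ with $2^{j-3}\le|t|<2^{j-2}$. The series $\Phi$ contains the terms $r^{-s}$ and $r'^{-s}$ with $r=2-2^{-j}$ and $r'=2-2^{-j-1}$, and $1/32\le|t|\log(r'/r)\le1/8$. Both terms have modulus $\gg1/d$, so $\Phi(\sigma)-\Re\Phi(s)\gg1/d$. On the other hand, $\Phi(\sigma)=1+O(c_3/d)+o(1/d)$ by \eqref{eq:betasize} and \eqref{eq:eigen}. So $\Re\Lambda(s)<1$ if $c_3$ is small. \qed

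\section{Proof of the high frequency bound}\label{sec:high}

\subsection{Setup}

We choose absolute constants $M$, $K$ and $C_0$, each large in terms of the earlier ones. Put $\theta=(8/9)^M$ and $\tau=|t|\ge C_0\beta$. For $\g\in T^M$ let
\[
p_\g(w)=r_\g(w)^{-\beta}h(\g.w)/h(w).
\]
Then $\sum_\g p_\g=1$, and $\Lip\log p_\g\le54\beta$ by \eqref{eq:h}. The functions $f_N=h^{-1}\LL_{\beta+it}^{MN}1$ satisfy $f_{N+1}=\sum_\g p_\g r_\g^{-it}f_N\circ\g$. Starting from $H_0=1/h$, define
\[
G_N=\Big(\sum_\g p_\g H_N^2\circ\g\Big)^{1/2},\qquad\epsilon_N=1-\frac{|f_{N+1}|^2}{G_N^2},\qquad H_{N+1}=e^{-\epsilon_N/100}G_N .
\]
Writing $|\nabla f|$ for the pointwise Lipschitz constant, we claim that
\begin{equation}\label{eq:major}
|f_N|\le H_N,\qquad|\nabla f_N|\le40\tau H_N,\qquad\Lip\log H_N\le\tau .
\end{equation}
This holds for $N=0$. If it holds for $N$, then $\Lip\log G_N\le27\beta+\theta\tau\le\tau/2$. By Cauchy--Schwarz, $|f_{N+1}|\le G_N$ and $|\nabla f_{N+1}|\le(54\beta+18\tau+40\theta\tau)G_N\le20\tau G_N$. So $0\le\epsilon_N\le1$ and $\Lip\epsilon_N\le41\tau$, and \eqref{eq:major} follows for $N+1$.

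\subsection{Points with little cancellation}

\begin{lem}\label{lem:sparse}
Let $0<D\le1/100$, and let $w,w'\in\Delta$ satisfy $\tau\|w-w'\|\le D$ and $\epsilon_N(w),\epsilon_N(w')\le x$. Then $\tau|w_j-w_j'|\le D/4$ for all but $O_M(xd/D^2)$ indices $j$.
\end{lem}

\begin{proof}
In this proof, constants without a subscript do not depend on $M$. Put $\delta=\theta D$. Call $\g\in T^M$ \emph{good} if, at both $w$ and $w'$,
\[
|r_\g^{-it}f_N\circ\g-f_{N+1}|^2+(H_N^2-|f_N|^2)\circ\g\le\delta^2G_N^2 .
\]
The $p_\g$-average of the left side is exactly $\epsilon_NG_N^2$. We use only the $(d-1)^M$ words in which every $m$ is $1$. They correspond to the sequences $(j_1,\dots,j_M)$ with $j_1\ne1$ and $j_{i+1}\ne j_i$, and each has $p_\g\gg2^{-M\beta}\gg_M(d-1)^{-M}$. So the proportion of them that are not good is at most $\nu=C_Mx/\delta^2$, for some $C_M\ge1$. We may assume $\nu\le\theta$, since otherwise $d\le\nu d/\theta$ and there is nothing to prove.

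Let $\g$ be good. At both points $|f_{N+1}|\ge0.9G_N$, so $H_N\circ\g\le2|f_N\circ\g|$. Since $\tau\|\g.w-\g.w'\|\le\delta$, \eqref{eq:major} gives $f_N(\g.w')/f_N(\g.w)=1+O(\delta)$. Comparing arguments, $t\log(r_\g(w')/r_\g(w))$ is independent of $\g$ modulo $2\pi$, up to $O(\delta)$. It is at most $18D$ in absolute value, so the same holds without reduction modulo $2\pi$. Hence there is $q=1+O(D/\tau)$ such that $\xi=\tau(w'-qw)$ satisfies
\begin{equation}\label{eq:good}
r_\g(\xi)=O(\delta)\,r_\g(w)
\end{equation}
for all good $\g$. By Lemma \ref{lem:contract}, \eqref{eq:good} also holds for a good word followed by one more letter. Note that $\|\xi\|$ and $|S(\xi)|$ are $O(D)$.

For a sequence $\omega=(j_1,\dots,j_p)$ write $r_\omega=S\circ A_{j_p}\cdots A_{j_1}$. By \eqref{eq:dual}, $r_\omega=\sum u_i\ell_i$ with $u\ge0$ and $u_{j_1}\ge S(u)/2$. So for $j\ne j_1$,
\begin{equation}\label{eq:insert}
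r_{(j,\omega)}=r_\omega+r_\omega(e_j)\ell_j,\qquad r_\omega(e_j)\ge\tfrac12\max_ir_\omega(e_i).
\end{equation}
For $j\ge2$, let $\nu_j$ be the proportion of the sequences beginning with $j$ that are not good. At most $4\nu d$ indices have $\nu_j\ge1/4$. Take any other $j\ge2$. At least half of our sequences $\omega$ have $j_1\ne j$, and $\nu+\nu_j<1/2$. So for one of them, both $\omega$ and the first $M$ terms of $(j,\omega)$ are good. Then \eqref{eq:good} and \eqref{eq:insert} give $\ell_j(\xi)=O(\delta)$.

If $8\nu d\ge1$, we count $j=1$ as one more exception. Otherwise no $j\ge2$ is exceptional. At least half of our sequences have the form $(i,\omega)$ with $\omega$ not beginning with $1$, and $\nu+(d-1)\nu<1/2$. So for one of them, both $(i,\omega)$ and the first $M$ terms of $(i,1,\omega)$ are good. Since $r_{(i,1,\omega)}-r_{(i,\omega)}=r_\omega(e_1)(\ell_1+\ell_i)$, we get $\ell_1(\xi)=O(\delta)$.

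In all cases $\ell_j(\xi)=O(\delta)$ with at most $12\nu d$ exceptions. Therefore $(d-1)S(\xi)=\sum_j\ell_j(\xi)=O(d\delta+\nu dD)$, and so $S(\xi)=O(\delta)$. For the unexceptional $j$ we conclude that
\[
\tau(w_j'-w_j)=(1-w_j)S(\xi)-\ell_j(\xi)=O(\theta D).
\]
This is at most $D/4$ in absolute value when $M$ is large.
\end{proof}

Put $\rho=1/(100\tau)$, and call a set \emph{small} if its diameter is at most $\rho/K^2$.

\begin{cor}\label{cor:cover}
There is $C_1=C_1(M,K)\ge1$ such that every subset of $\{\epsilon_N\le x\}$ of diameter at most $\rho$ is a union of at most $\exp(C_1xd\log d)$ small sets.
\end{cor}

\begin{proof}
Suppose the set has diameter at most $D/\tau\le\rho$, and fix a point $w$ of it. Label each of its points $w'$ by the integer vector nearest to $2\tau(w'-w)/D$, rounding ties towards zero. The labels lie in $\{0,\pm1,\pm2\}^d$ and have at most $E=O_M(xd/D^2)$ nonzero entries. So there are at most $(4d+1)^{\lfloor E\rfloor}$ labels, and points with the same label are within $D/(2\tau)$ of each other. Repeat this halving $\lceil2\log_2K\rceil$ times.
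\end{proof}

\subsection{Separation of the branches}

For $\g\in T^M$ let $|\g|=\prod(m_i+1)$, and call $\g$ \emph{tame} if $|\g|\le K$. Projective maps send segments to segments. So by Lemma \ref{lem:contract}, taking the preimage in $\Delta$ under $\g$ multiplies diameters by at most $|\g|^2$.

\begin{lem}\label{lem:two}
A small set meets $\g.\Delta_0$ for at most $2^M$ tame words $\g$.
\end{lem}

\begin{proof}
Removing one letter at a time, it suffices to show that a set $B\subset\Delta$ of diameter at most $\rho$ meets at most two of the sets $(j,m).\Delta_0$ with $m\le K$. Put $X(w')=1/(1-w_1')$ and $Y_i(w')=w_i'X(w')$, so that $\sum_{i\ge2}Y_i=1$. If $w'=(j,m).w$ with $w\in\Delta_0$, then
\[
X=m+x,\qquad Y_j\ge x/2,\qquad\text{where }x=1/(1-w_j)\in[1,2].
\]
If $B$ contains such a point, then $X$ and the $Y_i$ vary by at most $1/10$ on $B$, as $C_0$ is large. When only one $j$ occurs, this leaves at most two values of $m$. When two values of $j$ occur, both have $0.4\le Y_j\le0.6$ on $B$. Then no third occurs, and $x\le1.2$, which determines $m$.
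\end{proof}

We have $r_\g\ge\max((3/2)^M,2^{-M}|\g|)$, $\beta>2$ and $d-1\le2^\beta$. So $M$ and then $K$ can be chosen, independently of $d$, such that
\begin{gather}
2^M\sup_\g\|p_\g\|_\infty\le C2^M(2/3)^{M\beta}\le C\theta^{\beta/2}\le\frac1{4d},\label{eq:tame}\\
\sum_{|\g|>K}|\g|^{1/2}\|p_\g\|_\infty\le C2^{M\beta}K^{-\beta/8}\sum_\g|\g|^{-5/4}\le C(8^MK^{-1/8})^\beta\le\frac1{32d}.\label{eq:wild}
\end{gather}

\subsection{Proof of Proposition \ref{prop:high}}

Fix $N$ and $w^0\in\Delta_0$. Run the Markov chain $w^{i+1}=\g_i.w^i$, choosing $\g_i\in T^M$ with probability $p_{\g_i}(w^i)$. Put
\[
X_i=\sum_{l<i}\epsilon_{N-1-l}(w^l),\qquad Y_i=\sum_{l<i,\ |\g_l|>K}\log|\g_l| .
\]
The definition of the majorants gives $H_N(w^0)^2=\mathbf E\big[e^{-X_N/50}H_0(w^N)^2\big]\ll\mathbf E\,e^{-X_N/50}$.

Let $A=2C_1d\log d$. Define measures on $\Delta_0$ by $\mu_i(B)=\mathbf E[e^{-AX_i-2dY_i};\,w^i\in B]$, and let $q_i$ be the supremum of $\mu_i(B)$ over small $B$. Take a small $B$ and write $\epsilon=\epsilon_{N-1-i}$. If $\g$ is tame, Corollary \ref{cor:cover} gives
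\[
\int_{\g^{-1}B}e^{-A\epsilon}\,d\mu_i=\int_0^\infty Ae^{-Ax}\mu_i\big(\g^{-1}B\cap\{\epsilon\le x\}\big)\,dx\le2q_i .
\]
For any $\g$, the set $\g^{-1}B$ is covered by $|\g|^{2d}$ small cubes, so $|\g|^{-2d}\mu_i(\g^{-1}B)\le q_i$. By Lemma \ref{lem:two}, \eqref{eq:tame} and \eqref{eq:wild},
\[
q_{i+1}\le\Big(\frac2{4d}+\frac1{32d}\Big)q_i\le\frac{q_i}d .
\]
As $\Delta_0$ is covered by $(C\tau)^d$ small sets, $\mathbf E\,e^{-AX_N-2dY_N}\le(C\tau)^dd^{-N}$.

By \eqref{eq:wild}, $\mathbf E\,e^{Y_N/2}\le e^{N/(32d)}$. So the event $Y_N\ge N/(8d)$ has probability at most $e^{-N/(32d)}$. On its complement the integral of $e^{-AX_N}$ is at most $(C\tau)^dd^{-N}e^{N/4}\le(C\tau)^dd^{-N/2}$. Jensen's inequality with exponent $1/(50A)$ now gives
\[
\mathbf E\,e^{-X_N/50}\le e^{-N/(32d)}+C\tau\,e^{-N/(200C_1d)} .
\]
This bounds $H_N$ on $\Delta_0$, and $\sup_\Delta H_{N+1}\le\sup_{\Delta_0}H_N$. By \eqref{eq:major} and \eqref{eq:h}, the proposition follows for powers of $\LL_s$ divisible by $M$. The remaining powers are handled by \eqref{eq:trivial}. \qed

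\section{Proof of the continuation to $\Re s>d/2$}\label{sec:axis}

\subsection{Setup}

We prove Theorem \ref{thm:axis}. Constants may now depend on $d$, on $\sigma_0$, and on the parameters $p,\e$ below. We may assume $\sigma_0\le\sigma\le\beta+1$.

A word $\g$ acts on $\Delta$ with Jacobian $r_\g^{-d}$. We have $\g.w'-\g.w=(r_\g(w)/r_\g(w'))\,d_w\g(w'-w)$. So by Lemma \ref{lem:contract}, the derivatives of $\g$ of each positive order are $O(1/r_\g)$, and those of $\log r_\g$ are $O(1)$. In particular
\[
\|\LL_s^Nf\|_{C^p}\ll\big((2/3)^p\|\LL_\sigma1\|_\infty\big)^N\|f\|_{C^p}+O_{N,s}(\|f\|_{C^{p-1}}).
\]
By Hennion's theorem \cite{He}, the essential spectral radius of $\LL_s$ on $C^p(\Delta)$ is at most $(2/3)^p\|\LL_\sigma1\|_\infty$, which is less than $1$ for large $p$. The analytic Fredholm theorem then continues $\psi_s=(1-\LL_s)^{-1}1$ meromorphically.

For $\tau=|t|\ge1$ put $\|f\|_{p,\tau}=\sum_{|\mu|\le p}\tau^{-|\mu|}\|\partial^\mu f\|_{L^2(\Delta_0)}$.

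\begin{prop}\label{prop:sobolev}
There are $p\ge d$ and $N$ such that $\|\LL_s\|_{p,\tau}\ll1$ and $\|\LL_s^N\|_{p,\tau}\le1/2$ for all large $\tau$.
\end{prop}

This implies the theorem. Indeed, $\sum_N\LL_s^N1$ then converges for large $\tau$, with $\|\psi_s\|_{p,\tau}\ll1$. Sobolev's inequality at scale $1/\tau$ bounds $\|f\|_{(s)}$ on $\Delta_0$ by $O(\tau^{(d-1)/2}\|f\|_{p,\tau})$, and $\psi_s=1+\LL_s\psi_s$ extends the bound to $\Delta$.

To prove the proposition we use the chain rule in the form
\begin{equation}\label{eq:chain}
\tau^{-|\mu|}\partial^\mu(r_\g^{-s}f\circ\g)=r_\g^{-s}\sum_{|\mu'|\le|\mu|}b_{\g,\mu,\mu'}\,(\tau^{-|\mu'|}\partial^{\mu'}f)\circ\g,\qquad b_{\g,\mu,\mu'}\ll r_\g^{-|\mu'|}.
\end{equation}
The coefficients are smooth near $\Delta_0$, uniformly in $t$.

\subsection{Overlaps in position and frequency}

Let $W_X$ be the set of $\g\in T^N$ with $X\le r_\g(e_1)<2X$. For these words $r_\g\asymp X$ on $\Delta$. For $P\ge1$ define a compact set of covectors at $w$ by
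\[
F_\g(w)=\{-d_w\log r_\g+\xi\circ d_w\g:\ |\xi|\le P\}.
\]

\begin{lem}\label{lem:overlap}
Let $\e>0$. Uniformly in $N$, $X$, $P$ and $w\in\Delta_0$:
\begin{enumerate}
\item[(a)] $|W_X|\ll X^d$;
\item[(b)] a point lies in at most two of the sets $\g.\Delta_0$, $\g\in T^N$;
\item[(c)] a covector lies in $O(X^\e P^d)$ of the sets $F_\g(w)$, $\g\in W_X$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(j_1,\dots,j_q)$ be the sequence of $\g$, and put $\bar x^i=A_{j_{i+1}}\cdots A_{j_q}\mathbf 1$. These positive integer vectors decrease coordinatewise with $i$. For $i<q$, the coordinate $j_{i+1}$ of $\bar x^i$ exceeds half the sum. So $\bar x^i$ determines $j_{i+1},\dots,j_q$. By \eqref{eq:dual}, $\|\bar x^0\|\ll X$, which gives (a).

For (b), move the exchanges of coordinates to the beginning instead. Then $\g.\Delta_0$ is the projective image of $A_{i_1}\cdots A_{i_{q+1}}\R_{\ge0}^d$, for a sequence that determines $\g$ and consists of $N$ runs followed by one different term. For $y\ge0$, we have $A_j^{-1}y\ge0$ only if $y_j\ge S(y)/2$. So a point determines these terms one by one, unless a multiple of some $e_j+e_{j'}$ is reached. In that case there are two choices. Each leads to a multiple of a basis vector, after which no further choice arises.

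For (c), represent a covector $\phi$ by the linear form $u$ on $\R^d$ with $u(w)=1$ and $u=-\phi$ on $\ker S$. If $\phi\in F_\g(w)$, then $r_\g(w)u=(S+u')\circ A_{j_q}\cdots A_{j_1}$, where $u'$ has norm $O(P)$ and vanishes at $A_{j_q}\cdots A_{j_1}w$. Each form $u'\circ A_{j_q}\cdots A_{j_{i+1}}$ vanishes at a point of the standard simplex, and it is $O(P)$ on $\ker S$ by the $\ell^1$ bound of Lemma \ref{lem:contract}. So it has norm $O(P)$. Let $x^0$ be the coordinate vector of $Xu$ in the basis $\ell_1,\dots,\ell_d$, and put $x^i=A_{j_i}^{-1}x^{i-1}$. Then $x^i$ depends only on $\phi$ and $j_1,\dots,j_i$, and \eqref{eq:dual} gives
\[
x^i=c_\g\bar x^i+O(P),\qquad c_\g\asymp1 .
\]

Fix a small $\eta>0$ and reveal the terms $j_i$ in order, for as long as $\|x^i\|\ge P/\eta$. The next term $j$ must satisfy $x_j^i\ge(\frac12-O(\eta))S(x^i)$. So it is determined unless two coordinates $j,j'$ of $\bar x^i$ are both $(\frac12+O(\eta))S(\bar x^i)$, and then there are two choices. After such a choice, all coordinates but one of $\bar x^{i+1}$ are $O(\eta\|\bar x^i\|)$. Hence the norm drops by a factor $O(\eta)$ before the next choice. If $\eta$ is small in terms of $\e$, there are therefore $O(X^\e)$ possible beginnings. At the first $i$ with $\|x^i\|<P/\eta$ there are $O(P^d)$ possibilities for $\bar x^i$, and $\bar x^i$ determines the rest.
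\end{proof}

\begin{lem}\label{lem:orth}
Let $0<\e\le1$ and $p\ge d/\e$. Let $\mathcal Vf=\sum_{\g\in W_X}c_\g r_\g^{-s}f\circ\g$ with $c_\g\in[0,1]$. If $\tau$ is large in terms of $X$ and $N$, then $\|\mathcal V\|_{p,\tau}\ll X^{d/2-\sigma+d\e}$, with a constant independent of $X$ and $N$.
\end{lem}

\begin{proof}
Extend $f$ to the hyperplane $S=1$ by Stein's extension operator, which is bounded on all Sobolev spaces simultaneously. Let $P=X^\e$, and write $f=f'+f''$, where $f'$ contains the frequencies $|\xi|\le P\tau$. Then $\tau^{-|\mu'|}\|\partial^{\mu'}f''\|_2\ll P^{|\mu'|-p}\|f\|_{p,\tau}$. By \eqref{eq:chain} and Lemma \ref{lem:overlap}(a), $f''$ contributes $O(X^dX^{d/2-\sigma}P^{-p}\|f\|_{p,\tau})$, which is acceptable.

For $f'$, by \eqref{eq:chain} we must bound $\sum_\g u_\g$ in $L^2(\Delta_0)$, where $u_\g=b_\g r_\g^{-it}g\circ\g$. Here $g$ has frequencies $|\xi|\le P\tau$, and $b_\g\ll X^{-\sigma}$ is smooth uniformly in $t$. Choose finitely many smooth $\chi_i$ with $\sum\chi_i^2\le1$, with equality on $\Delta_0$. Since $W_X$ is finite, Lemma \ref{lem:overlap} and compactness let us take their supports so small, independently of $t$, that two things hold. First, the images under the words $\g$ of the union of the supports overlap at most twice. Second, for each $i$ there are open sets $F_{\g,i}$ that contain $F_\g(w)$ for all $w\in\operatorname{supp}\chi_i$ and overlap $O(X^\e P^d)$ times.

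Insert the Fourier expansion of $g$ into the Fourier transform of $\chi_iu_\g$ at $\xi'$. The phase in $w$ is $-t\log r_\g(w)+\xi(\g.w)-\xi'(w)$. For $\xi'\notin tF_{\g,i}$ its gradient is $\gg_{X,N}\tau+|\xi'|$. Repeated integration by parts shows that the part of the transform outside $tF_{\g,i}$ has $L^2$ norm $O_{X,N}(\|g\|_2/\tau)$. Plancherel's theorem, Cauchy--Schwarz and a change of variables now give, for large $\tau$,
\[
\Big\|\sum_\g u_\g\Big\|^2_{L^2(\Delta_0)}\ll X^\e P^d\sum_{i,\g}\|\chi_iu_\g\|_2^2+o(\|g\|_2^2)\ll X^{(d+1)\e+d-2\sigma}\|g\|_2^2 .\qedhere
\]
\end{proof}

\subsection{Long runs}

Lemma \ref{lem:orth} deals with finitely many words at a time. Letters with large $m$ need a bound that is uniform in $t$.

\begin{lem}\label{lem:poisson}
Let $1\le Q\le\tau^2$. Let $G$ be a $C^1$ function supported in $[Q/2,2Q]$, with $\|G\|_2\le B$ and $\|(xG)'\|_2\le(1+\tau/Q)B$. Then
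\[
\int_1^2\Big|\sum_{m\in\Z}(x+m)^{-it}G(x+m)\Big|^2dx\ll B^2 .
\]
\end{lem}

\begin{proof}
Write $J[H](\xi)=\int x^{-it}H(x)e^{-i\xi x}dx$ and $\varphi=J[G]$. By Parseval's identity, the integral is $\sum_{\xi\in2\pi\Z}|\varphi(\xi)|^2$.

Integration by parts gives $\xi\varphi'-it\varphi=-J[(xG)']$. So the derivative of $|\varphi|$ is at most $|J[(xG)']|/|\xi|$ in absolute value. As in Gallagher's proof of the large sieve, bound $|\varphi(\xi)|^2$ by a constant times the integral of $|\varphi|^2+(|\varphi|')^2$ over $[\xi-1,\xi+1]$. The points $\xi\in2\pi\Z$ with $|\xi|>\tau/(4Q)$ satisfy $|\xi|\gg1+\tau/Q$, so they contribute $O(B^2)$.

For $|\xi|\le\tau/(4Q)$, integrate by parts and expand a geometric series:
\[
\varphi(\xi)=-i\,J\Big[\Big(\frac{xG}{t+\xi x}\Big)'\Big](\xi)=-i\sum_{q\ge0}\frac{(-\xi)^q}{t^{q+1}}\,J[(x^{q+1}G)'](\xi).
\]
For any $H$ supported in $[Q/2,2Q]$ we have $\sum_{\xi\in2\pi\Z}|J[H](\xi)|^2\ll Q\|H\|_2^2$. So the $\ell^2$ norm of $\varphi$ over these $\xi$ is
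\[
\ll\sum_{q\ge0}2^{-q}(q+1)\,\tau^{-1}Q^{1/2}(1+\tau/Q)B\ll B .\qedhere
\]
\end{proof}

Fix a smooth $\chi\ge0$ supported in $[1/2,2]$ such that $\sum_Q\chi(m/Q)=1$ for $m\ge1$, where $Q=1,2,4,\dots$. Let $U_Q$ be $\LL_s$ with the term of $(j,m)$ multiplied by $\chi(m/Q)$.

\begin{lem}\label{lem:tail}
For $p\ge d$ and $\tau\ge1$ we have $\|U_Q\|_{p,\tau}\ll Q^{d/2-\sigma}$.
\end{lem}

\begin{proof}
We treat each $j$ separately. Put $x=1/(1-w_j)\in[1,2]$, so that $r_\g=(x+m)/x$. Cauchy--Schwarz and Lemma \ref{lem:overlap}(b) give
\[
\Big\|\sum_{Q/2\le m\le2Q}r_\g^{-\sigma}|g|\circ\g\Big\|_2\ll Q^{(d+1)/2-\sigma}\|g\|_2 .
\]
This settles bounded $Q$, and any term that carries an extra factor $O(1/Q)$. In \eqref{eq:chain} the terms with $\mu'\ne0$ carry such a factor. Also $b_{\g,\mu,0}$ differs by $O(1/Q)$ from the bounded function $\tau^{-|\mu|}x^{-s}\partial^\mu x^s$, which is independent of $m$. So it suffices to bound $\|U_Qf\|_2$, and for the same reason we may replace $\chi(m/Q)$ by $\chi((x+m)/Q)$.

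If $Q>\tau^2$, then $|U_Qf|\ll Q^{1-\sigma}\|f\|_\infty\ll Q^{1-\sigma+(d-1)/4}\|f\|_{p,\tau}$. This is enough because $d\ge3$.

If $Q\le\tau^2$, write $w=e_j+(v-e_j)/x$, with $v$ in the face $v_j=0$ of the standard simplex. Then $\g.w=e_1+(v'-e_1)/(x+m)$, where $v'$ is $v$ with coordinates $1$ and $j$ exchanged. For fixed $v$, apply Lemma \ref{lem:poisson} to
\[
G(u)=u^{-\sigma}\chi(u/Q)\,f\big(e_1+(v'-e_1)/u\big).
\]
We can take $B^2\ll Q^{-2\sigma}\int_{Q/2}^{2Q}(|f|^2+\tau^{-2}|\nabla f|^2)\,du$, the integrand being evaluated at $e_1+(v'-e_1)/u$. In the coordinates $(u,v')$, Lebesgue measure is a constant multiple of $u^{-d}du\,dv'$. Integration over $v$ gives $\|U_Qf\|_2^2\ll Q^{d-2\sigma}\|f\|_{1,\tau}^2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sobolev}}

Choose $\e\in(0,1]$ with $d\e<\sigma_0-d/2$, and $p\ge d/\e$. Let $\LL'=\sum_{Q\le Q_0}U_Q$. By Lemma \ref{lem:tail}, $\LL_s$ and $\LL'$ have norm $O(1)$ uniformly in $Q_0$ and $\tau$, and their difference has norm $O(Q_0^{d/2-\sigma_0})$. The operator $(\LL')^N$ is a finite sum of operators as in Lemma \ref{lem:orth}, over dyadic $X\ge\frac12(3/2)^N$. So we can fix $N$, independently of $Q_0$, such that $\|(\LL')^N\|_{p,\tau}\le1/4$ once $\tau$ is large in terms of $Q_0$. Finally fix $Q_0$ so that $\|\LL_s^N-(\LL')^N\|_{p,\tau}\le1/4$. \qed

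\begin{thebibliography}{AFW}
\small
\bibitem[AFW]{AFW} J.-F. Arnoldi, F. Faure and T. Weich, Asymptotic spectral gap and Weyl law for Ruelle resonances of open partially expanding maps, \emph{Ergodic Theory Dynam. Systems} 37 (2017), 1--58.
\bibitem[AD]{AD} A. Avila and V. Delecroix, Some monoids of Pisot matrices, arXiv:1506.03692.
\bibitem[BLT]{BLT} A. Backus, J. Leng and Z. Tao, The fractal uncertainty principle via Dolgopyat's method in higher dimensions, arXiv:2302.11708.
\bibitem[BV]{BV} V. Baladi and B. Vall\'ee, Euclidean algorithms are Gaussian, \emph{J. Number Theory} 110 (2005), 331--386.
\bibitem[B1]{B1} A. Baragar, Asymptotic growth of Markoff--Hurwitz numbers, \emph{Compositio Math.} 94 (1994), 1--18.
\bibitem[B2]{B2} A. Baragar, The exponent for the Markoff--Hurwitz equations, \emph{Pacific J. Math.} 182 (1998), 1--21.
\bibitem[DL]{DL} R. De Leo, Rigorous computation of norm exponents of real and complex self-projective IFS, with applications to circle packings, continued fractions and the Levitt--Yoccoz gaskets, arXiv:2611.36932.
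\bibitem[D]{D} D. Dolgopyat, On decay of correlations in Anosov flows, \emph{Ann. of Math.} 147 (1998), 357--390.
\bibitem[DJ]{DJ} S. Dyatlov and L. Jin, Dolgopyat's method and the fractal uncertainty principle, \emph{Anal. PDE} 11 (2018), 1457--1485.
\bibitem[F]{F} F. Faure, Semiclassical origin of the spectral gap for transfer operators of a partially expanding map, \emph{Nonlinearity} 24 (2011), 1473--1498.
\bibitem[GMR]{GMR} A. Gamburd, M. Magee and R. Ronan, An asymptotic formula for integer points on Markoff--Hurwitz varieties, \emph{Ann. of Math.} 190 (2019), 751--809.
\bibitem[He]{He} H. Hennion, Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens, \emph{Proc. Amer. Math. Soc.} 118 (1993), 627--634.
\bibitem[Hu]{H} A. Hurwitz, \"Uber eine Aufgabe der unbestimmten Analysis, \emph{Arch. Math. Phys.} (3) 11 (1907), 185--196.
\bibitem[LvF]{LvF} M. Lapidus and M. van Frankenhuijsen, \emph{Fractal Geometry, Complex Dimensions and Zeta Functions}, Springer, 2006.
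\bibitem[LP]{LP} P. Lax and R. Phillips, The asymptotic distribution of lattice points in Euclidean and non-Euclidean spaces, \emph{J. Funct. Anal.} 46 (1982), 280--350.
\bibitem[Li]{Li} J. Li, Fourier decay, renewal theorem and spectral gaps for random walks on split semisimple Lie groups, arXiv:1811.06484.
\bibitem[MR]{MR} G. McShane and I. Rivin, Simple curves on hyperbolic tori, \emph{C. R. Acad. Sci. Paris S\'er. I} 320 (1995), 1523--1528.
\bibitem[R]{Ri} M. S. Risager, Counting Markov triples and simple geodesics, arXiv:2610.36069.
\bibitem[T]{T} M. Tsujii, Decay of correlations in suspension semi-flows of angle-multiplying maps, \emph{Ergodic Theory Dynam. Systems} 28 (2008), 291--317.
\bibitem[TZ]{TZ} M. Tsujii and Z. Zhang, Smooth mixing Anosov flows in dimension three are exponentially mixing, \emph{Ann. of Math.} 197 (2023), 65--158.
\bibitem[Z]{Z} D. Zagier, On the number of Markoff numbers below a given bound, \emph{Math. Comp.} 39 (1982), 709--723.
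\end{thebibliography}

\end{document}
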